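\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fd{{\mathfrak d}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\Cl{\mathrm{Cl}}
\def\eps{\varepsilon}

\begin{document}

\title[Norm-Euclidean rings of $S$-integers]{Every number field is norm-Euclidean after inverting a few small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integers of any number field are known to become norm-Euclidean once finitely many primes are inverted, but the classical argument inverts all primes up to a power of the discriminant~$\Delta$. Using the Riemann Hypothesis for Dedekind zeta functions, whose proof has recently been announced, we show that the primes of norm $O(\log^2\Delta)$ suffice, which matches Bach's bound for generating the class group. We also show that $O_\eps((\log\Delta)^{1+\eps})$ primes are enough, and that the exponent $1$ is best possible. The main step is an unconditional Berend-type theorem with polynomial bounds.
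\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K\neq\Q$ be a number field of degree $n$, and let $\Delta$ be the absolute value of its discriminant. For a finite set $S$ of prime ideals, write $\cO_S$ for the ring of elements of $K$ that are integral outside $S$. Write $N_S(\xi)$ for the norm of the part of the fractional ideal $(\xi)$ prime to $S$, with $N_S(0)=0$. The ring $\cO_S$ is called norm-Euclidean if
\[
m_S(\xi):=\inf_{\gamma\in\cO_S}N_S(\xi-\gamma)<1\qquad\text{for every }\xi\in K,
\]
and $M_S(K):=\sup_{\xi\in K}m_S(\xi)$ is its Euclidean minimum. Taking $S$ empty gives the classical notion of a norm-Euclidean field.

Most of what is known about the classical notion says that it is rare. The quadratic examples were listed around 1950 \cite{CD,BSD}. Davenport proved finiteness for complex cubic fields, and Heilbronn did so for cyclic fields of each prime degree; see the survey \cite{Lem}. Bagger, Booker, Kerr, McGown, Starichkova and Trudgian \cite{BBKMST} showed that exactly $13$ cyclic cubic fields are norm-Euclidean, and Bagger, Booker and Trudgian \cite{BBT} have since completed the complex cubic case. Lezowski and McGown \cite{LM} settled the cyclic fields of degrees $5$ and $7$ using the Generalised Riemann Hypothesis. Heilbronn \cite{Hei} expected infinitely many examples among totally real cubic fields. That would give infinitely many fields of class number one, and we do not prove it.

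One can, however, ask how far an arbitrary field is from being norm-Euclidean. O'Meara \cite{OM} proved that for every $K$ some $\cO_S$ is norm-Euclidean. A pigeonhole argument going back to Hurwitz shows that it is enough to invert the rational primes up to about $\sqrt\Delta$; see Queen \cite{Queen} and Lenstra \cite{Len1}. To our knowledge, all previous general bounds for the size or the number of the primes are powers of $\Delta$.

A necessary condition is that $S$ generate the class group. Bach \cite{Bach} showed that the primes of norm $O(\log^2\Delta)$ do so, assuming the Extended Riemann Hypothesis (ERH) for Dedekind zeta functions. On ERH, a principal ring $\cO_S$ with infinitely many units is Euclidean for some function \cite{Wein,Len2}. This says nothing about the norm: the cyclic cubic field of conductor $73$ has class number one and is not norm-Euclidean.

The Riemann Hypothesis for Dirichlet $L$-functions was proved in November 2026 \cite{Alp,Liu1}, and proofs of ERH for all number fields have since been announced by OpenAI and by Alp\"oge; see the account in \cite[Section~2]{Outlook}. We use ERH in one place, Lemma~\ref{lem:primes}. A reader who prefers not to rely on these announcements should read the next two theorems as conditional on it.

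\begin{theorem}\label{T:size}
There is an absolute constant $C$ with the following property. For every number field $K\ne\Q$, and every finite set $S$ containing all primes of norm at most $C\log^2\Delta$, the ring $\cO_S$ is norm-Euclidean. Moreover $M_S(K)=1/\Lambda$, where $\Lambda$ is the least norm of a prime outside $S$.
\end{theorem}

The constant does not depend on the degree, and $1/\Lambda$ is the smallest value that $M_S(K)$ could take. Any improvement in the order of the bound would improve Bach's theorem. If the primes may be chosen, then far fewer are needed.

\begin{theorem}\label{T:number}
Let $\eps>0$. Every number field $K\neq\Q$ has a set of $O_\eps((\log\Delta)^{1+\eps})$ primes, each of norm $O_\eps(\log^2\Delta)$, such that $\cO_S$ is norm-Euclidean for every finite set $S$ containing them.
\end{theorem}

Genus theory shows that the exponent $1$ cannot be lowered, even for the fields studied in \cite{BBKMST}.

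\begin{prop}\label{P:lower}
There is a constant $c>0$ such that each of the following holds for infinitely many cyclic cubic fields.
\begin{enumerate}
\item[(i)] If $\cO_S$ is norm-Euclidean, then $\#S\ge c\log\Delta/\log\log\Delta$.
\item[(ii)] If $\cO_S$ is norm-Euclidean, then $S$ contains a prime of norm at least $c\log\Delta\log\log\Delta$.
\end{enumerate}
\end{prop}

Thus the number of primes that must be inverted has maximal order $(\log\Delta)^{1+o(1)}$. We have not computed the constants in these results. Section~\ref{sec:overview} describes the proofs and their sources.

\section{Overview}\label{sec:overview}

The \emph{denominator} of $\xi\in K$ is the integral ideal $\fb$, prime to $S$, such that $\fb\cO_S=\{c\in\cO_S: c\xi\in\cO_S\}$. Directly from the definitions,
\begin{equation}\label{eq:trivial}
m_S(\xi)\ge 1/N\fb\qquad(\xi\notin\cO_S),
\end{equation}
and
\begin{equation}\label{eq:invariance}
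m_S(u\xi+\gamma)=m_S(\xi)\qquad(u\in\cO_S^\times,\ \gamma\in\cO_S).
\end{equation}
We treat small and large denominators by different methods.

If $S$ generates the ray class group modulo $\fb$, then equality holds in \eqref{eq:trivial}. When $S$ consists of the primes of norm at most $y$, ERH gives this for $\log(\Delta N\fb)\le c\sqrt y$; see Section~\ref{sec:small}. This leaves all but finitely many denominators untreated. For those, the $S$-units may occupy only a tiny part of $(\cO_S/\fb\cO_S)^\times$.

By \eqref{eq:invariance}, it suffices to show that the orbit of $\xi$ under $\cO_S^\times$ enters a small neighbourhood of $0$ in a certain compact group. Cerri \cite{Cerri} applied Berend's rigidity theorem \cite{Berend} to Euclidean minima in this way; see also \cite{McG,SW}. The known effective forms of such rigidity, beginning with that of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}, save only an iterated logarithm. They therefore apply to denominators far beyond the range of ERH. Our main technical result, Theorem~\ref{T:large}, gives polynomial bounds when $S$ contains enough small primes, and so closes the gap.

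Its proof has three steps. First, Lemma~\ref{lem:sep} shows that a point with large denominator has many well-separated multiples. The argument is Khintchine's proof that a singular real number is rational. Secondly, we enlarge the scale of separation at a single prime $\fp$ of degree one. The pigeonhole principle then gives many points of the orbit which nearly agree away from $\fp$, and whose $\fp$-adic distances lie in a controlled range. Thirdly, we multiply these points by a random $S$-unit and use a second moment to move one of them close to $0$ (Proposition~\ref{P:dilate}). The last two steps follow the method of Host \cite{Host} and its finite form in \cite{BLMV}; compare also Alon and Peres \cite{AP}.

For the bounds to be polynomial, the random unit must have small exponential sums modulo a power of $\fp$, while its height is only polynomial in that modulus. We construct such a unit in Section~\ref{sec:exp}, using a sum-product estimate of Bourgain \cite{Bourgain}. Section~\ref{sec:proof} combines the two ranges of denominators, and Section~\ref{sec:lower} proves Proposition~\ref{P:lower}.

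\section{Large denominators I}\label{sec:I}

In this section we state our bound for large denominators and prove its geometric ingredients. Nothing in Sections~\ref{sec:I}--\ref{sec:II} uses ERH.

\begin{theorem}\label{T:large}
For each $\alpha\in(0,1]$ there is a constant $C_0=C_0(\alpha)\ge1$ with the following property. Suppose that $S$ contains a prime $\fp$ with $K_\fp=\Q_p$, and let $Q\ge\max\{2^n,\Delta,p\}$. Let $\Psi(X)$ be the number of integral ideals of norm at most $X$ composed of primes in $S\setminus\{\fp\}$, and suppose that
\begin{equation}\label{eq:smooth}
\Psi(X)\ge X^\alpha\qquad(Q\le X\le Q^{C_0}).
\end{equation}
Then $m_S(\xi)<1/Q$ for every $\xi\in K$ whose denominator has norm greater than $Q^{C_0}$.
\end{theorem}

We keep these hypotheses until the end of Section~\ref{sec:II}, and put $\beta=\alpha/2$. The value of $C_0$ is fixed last, and no other constant in these sections depends on it. Note that $Q\ge4$.

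Let $K_S=(K\otimes\R)\times\prod_{\fq\in S}K_\fq$. A point $z\in K_S$ has a coordinate $z_\sigma$ for each of the $n$ complex embeddings $\sigma$ of $K$, with $z_{\bar\sigma}=\overline{z_\sigma}$. For $\fq\in S$ put $|z|_\fq=N\fq^{-v_\fq(z)}$. Then
\[
N_S(z)=\prod_\sigma|z_\sigma|\prod_{\fq\in S}|z|_\fq
\]
extends $N_S$ to $K_S$. The subgroup $\cO_S$ is discrete and $G=K_S/\cO_S$ is compact. Let $\mu$ be the Haar measure on $K_S$ that gives $G$ mass $1$.

Given radii $t_\sigma=t_{\bar\sigma}>0$ and $t_\fq\in N\fq^{\Z}$, define a \emph{box} $B$ and a larger set $B^*$ by
\begin{align*}
B&=\{z: |z_\sigma|\le t_\sigma\text{ for all }\sigma,\ |z|_\fq\le t_\fq\text{ for all }\fq\in S\},\\
B^*&=\Bigl\{z: \sum_\sigma|z_\sigma|^2/t_\sigma^2\le n,\ |z|_\fq\le t_\fq\text{ for all }\fq\in S\Bigr\}.
\end{align*}
The \emph{size} of $B$ is $|B|=\prod_\sigma t_\sigma\prod_\fq t_\fq$. By the inequality of arithmetic and geometric means, $N_S\le|B|$ on $B^*$. Hence
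\begin{equation}\label{eq:empty}
B^*\cap\cO_S=\{0\}\qquad\text{if }|B|<1.
\end{equation}
If $K$ has signature $(r_1,r_2)$, then
\begin{equation}\label{eq:volume}
\mu(B)=2^{r_1}(2\pi)^{r_2}|B|/\sqrt\Delta\ge|B|/\sqrt\Delta.
\end{equation}
For real $\lambda>0$, the sets $\lambda B$ and $\lambda B^*$ are obtained by multiplying only the archimedean radii by $\lambda$. Thus $|\lambda B|=\lambda^n|B|$ and $\lambda B\pm\lambda'B\subseteq(\lambda+\lambda')B$, and the same inclusion holds for $B^*$. We write $BB'$ for the box whose radii are the products of those of $B$ and $B'$. Finally, we shall use the crude bound
\begin{equation}\label{eq:ideals}
\#\{\fa\text{ integral}:N\fa\le Z\}\le\zeta_K(2)Z^2\le2^nZ^2.
\end{equation}

\begin{lemma}\label{lem:units}
Let $Q^{8/\alpha}\le X\le Q^{C_0}$. There is a box $P$, with $\fp$-radius $1$ and $2^n|P|<X$, which contains a set $U$ of at least $X^\beta$ elements $u\in\cO_S^\times$ with $|u|_\fp=1$. If $p^j\ge X$, then the elements of $U$ are distinct modulo $\fp^j$.
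\end{lemma}

\begin{proof}
Put $Y=X/Q^2$. For each ideal $\fa$ counted by $\Psi(Y)$, Minkowski's theorem gives a non-zero $a\in\fa$ with $|a_\sigma|\le(N\fa\sqrt\Delta)^{1/n}$ for all $\sigma$. The integral ideal $\fc=a\fa^{-1}$ has norm at most $\sqrt\Delta$, so by \eqref{eq:ideals} it takes at most $2^n\Delta\le Q^2$ values. Some value therefore arises from at least
\[
Y^\alpha Q^{-2}\ge X^\alpha Q^{-4}\ge X^\beta
\]
pairs $(\fa,a)$. Fix one such pair $(\fa_0,a_0)$, and let $U$ consist of the quotients $a/a_0$. These generate the distinct ideals $\fa\fa_0^{-1}$, so they are distinct $S$-units and are units at $\fp$. They lie in the box $P$ with radii
\[
t_\sigma=(Y\sqrt\Delta)^{1/n}/|(a_0)_\sigma|,\qquad t_\fq=N\fq^{v_\fq(\fa_0)}.
\]
Its size is $Y\sqrt\Delta/N\fc$, whence $2^n|P|\le XQ^{-1/2}<X$.

If $u,u'\in U$ are congruent modulo $\fp^j$, then $u-u'$ lies in a box of size $2^n|P|p^{-j}$. For $p^j\ge X$ this forces $u=u'$, by \eqref{eq:empty}.
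\end{proof}

\begin{lemma}\label{lem:sep}
Let $P$ be a box with $2^n|P|<X$, and suppose that the denominator of $\xi\in K$ has norm at least $X$. Then there is a box $D$ of size $1/(Q^3X)$ such that
\[
c\xi\notin 2D+\cO_S\qquad\text{for every non-zero }c\in\cO_S\cap2P.
\]
\end{lemma}

\begin{proof}
Put $\delta=1/(Q^3X)$. For $j\ge0$, let $D_j$ have archimedean radii $(\delta p^{-j})^{1/n}$, radius $p^j$ at $\fp$, and radius $1$ at the other primes of $S$. Each $D_j$ has size $\delta$. If none has the required property, then for every $j$ there are $a_j,c_j\in\cO_S$ with
\[
0\ne c_j\in2P,\qquad c_j\xi-a_j\in2D_j.
\]
The boxes $D_j$ and $D_{j+1}$ lie in a common box $D_j'$ of size $p\delta$, so
\[
c_ja_{j+1}-c_{j+1}a_j=c_{j+1}(c_j\xi-a_j)-c_j(c_{j+1}\xi-a_{j+1})\in8PD_j'.
\]
This box has size $8^n|P|p\delta<4^npX\delta\le1$. By \eqref{eq:empty}, the fraction $a_j/c_j$ has a value $\xi'$ independent of $j$.

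Now $c_j(\xi-\xi')\in2D_j$. The $c_j$ lie in a finite set of non-zero elements, and the archimedean radii of $D_j$ tend to zero. Hence $\xi=\xi'$ and $c_0\xi\in\cO_S$. The denominator of $\xi$ then has norm at most $N_S(c_0)\le2^n|P|<X$, contrary to hypothesis.
\end{proof}

The next lemma is the argument of Bayer-Fluckiger \cite{BF}, written for $S$-integers.

\begin{lemma}\label{lem:cover}
If $|B|\ge\Delta$, then $K_S=\frac12B^*+\cO_S$.
\end{lemma}

\begin{proof}
By strong approximation, any point can be translated by $\cO_S$ so that $|z|_\fq\le t_\fq$ for all $\fq\in S$. We may still translate it by the fractional ideal
\[
\fa=\{\gamma\in\cO_S:|\gamma|_\fq\le t_\fq\text{ for all }\fq\in S\},
\]
which has norm $\prod_\fq t_\fq^{-1}$. Give $K\otimes\R$ the Euclidean norm $(\sum_\sigma|z_\sigma|^2)^{1/2}$, and consider the lattice $L=\{(\gamma_\sigma/t_\sigma)_\sigma:\gamma\in\fa\}$. Its dual consists of the vectors $(t_\sigma\overline{\gamma_\sigma})_\sigma$ with $\gamma\in(\fa\fd)^{-1}$, where $\fd$ is the different. The coordinates of a non-zero dual vector have product at least $|B|/\Delta\ge1$ in absolute value, so its length is at least $\sqrt n$.

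By Banaszczyk's theorem \cite[Theorem~2.2]{Ban}, the covering radius of a lattice of rank $n$, multiplied by the minimum of its dual, is at most $n/2$. Thus $L$ has covering radius at most $\sqrt n/2$, as required.
\end{proof}

\section{Exponential sum estimates}\label{sec:exp}

Here we construct the random multiplier. By a \emph{random unit} we mean a random variable $u$ taking finitely many values in $\cO_S^\times$, all with $|u|_\fp=1$. Write $e(x)=e^{2\pi ix}$. Since $K_\fp=\Q_p$, the quantity $e(au/q)$ is defined whenever $a\in\Z$ and $q$ is a power of $p$.

\begin{prop}\label{P:random}
There are $k\ge1$, $\tau>0$ and $C_1\ge8/\alpha$, depending only on $\alpha$ and with $k$ an integer, such that the following holds. For every power $T$ of $p$ with $Q^{C_1}\le T\le Q^{C_0}$, there is a random unit $u$ satisfying
\begin{equation}\label{eq:decay}
|\E\,e(au/q)|\le T^{-\tau}
\end{equation}
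for all powers $q$ of $p$ in $[T,T^3]$ and all $a$ prime to $p$. Its values lie in a box $P'$ with $\fp$-radius $1$ and $|P'|\le T^{2k}$.
\end{prop}

We need the following estimate, in which the modulus is arbitrary.

\begin{lemma}[Bourgain \cite{Bourgain}]\label{lem:bourgain}
For every $\kappa>0$ there are $\eta\in(0,1)$, $\tau'>0$ and an integer $k\ge1$ with the following property. Let $A_1,\dots,A_k\subseteq(\Z/q\Z)^\times$ satisfy $\#A_i>q^\kappa$. Suppose that, for every divisor $d>q^\eta$ of $q$, each residue class modulo $d$ contains fewer than $d^{-\kappa}\#A_i$ elements of $A_i$. Then, for $(a,q)=1$,
\[
\Bigl|\sum_{x_1\in A_1}\cdots\sum_{x_k\in A_k}e(ax_1\cdots x_k/q)\Bigr|\ll_\kappa q^{-\tau'}\,\#A_1\cdots\#A_k.
\]
\end{lemma}

\begin{cor}\label{cor:bourgain}
For every $\kappa>0$ there are $\eta\in(0,1)$, $\tau>0$ and positive integers $k,q_0$ with the following property. Let $q\ge q_0$, and let $\nu$ be a probability measure on $(\Z/q\Z)^\times$. Suppose that, for every divisor $d>q^\eta$ of $q$, each class modulo $d$ has mass at most $d^{-\kappa}$. If $x_1,\dots,x_k$ are independent with law $\nu$, then
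\[
|\E\,e(ax_1\cdots x_k/q)|\le q^{-\tau}\qquad\text{for }(a,q)=1.
\]
\end{cor}

\begin{proof}
Take $\eta,\tau',k$ from Lemma~\ref{lem:bourgain} with $\kappa/2$ in place of $\kappa$, and put $\delta=q^{-\eta\kappa/2}$. We have $\nu=\int_0^1\mathbf 1_{A_t}\,dt$, where $A_t=\{x:\nu(x)>t\}$. Call $t$ good if $t\,\#A_t\ge\delta$. For good $t$ and a divisor $d>q^\eta$, a class modulo $d$ contains at most
\[
d^{-\kappa}/t\le d^{-\kappa}\delta^{-1}\#A_t<d^{-\kappa/2}\#A_t
\]
elements of $A_t$. The case $d=q$ gives $\#A_t>q^{\kappa/2}$, so Lemma~\ref{lem:bourgain} applies to any $k$ of these sets. The remaining $t$ contribute mass at most
\[
\int_0^1\min\{q,\delta/t\}\,dt=\delta\bigl(1+\log(q/\delta)\bigr)
\]
to $\nu$. The expectation is therefore $O_\kappa(q^{-\tau'}+\delta\log q)$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:random}]
Apply Corollary~\ref{cor:bourgain} with $\kappa=\beta/3$. Choose an integer $I$ with $3^{-I}\le\eta$, and choose $C_1\ge3^I\cdot8/\alpha$ with $4^{C_1}\ge q_0$. For $0\le i\le I$, put $X_i=T^{3^{-i}}$, and let $U_i\subseteq P_i$ be given by Lemma~\ref{lem:units} with $X=X_i$. Let $w=u_0u_1\cdots u_I$, where the $u_i$ are independent and uniform on $U_i$.

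Let $q\in[T,T^3]$ be a power of $p$, and let $d>q^\eta$ divide $q$. Then $X_I\le d\le X_0^3$, so $X_i\le d\le X_i^3$ for some $i$. The elements of this $U_i$ are distinct modulo $d$. Conditioning on the other factors shows that $w$ lies in any given class modulo $d$ with probability at most $X_i^{-\beta}\le d^{-\beta/3}$.

The product $u$ of $k$ independent copies of $w$ therefore satisfies \eqref{eq:decay}. Its values lie in $P'=(P_0\cdots P_I)^k$, which has size at most $(X_0\cdots X_I)^k\le T^{2k}$.
\end{proof}

\section{Large denominators II}\label{sec:II}

We now prove Theorem~\ref{T:large}. We first show that, given many points differing only at $\fp$, a random unit moves one of them close to $0$.

\begin{prop}\label{P:dilate}
Let $T\ge Q^5$ be a power of $p$, and let $u$ be a random unit satisfying \eqref{eq:decay}, where $T^\tau\ge Q^{13}$. Let $B$ be a box of size $Q^{-3}$ and $\fp$-radius $t$. Suppose that $z_1,\dots,z_R\in K_S$ differ only in their $\fp$-coordinates, that $R\ge Q^{13}$, and that
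\[
T^2t\le|z_r-z_s|_\fp\le T^3t\qquad(r\ne s).
\]
Then $uz_r\in2B^*+\cO_S$ for some $r$ and some value of $u$.
\end{prop}

\begin{proof}
Define a continuous function on $G$ by
\[
F(z)=\frac1{\mu(B^*)}\sum_{\gamma\in\cO_S}\mu\bigl(B^*\cap(B^*+z+\gamma)\bigr).
\]
It vanishes outside $2B^*+\cO_S$. If $z\in\frac12B^*$, then $B^*\cap(B^*+z)$ contains $\frac12B^*$, so $F(z)\ge2^{-n}$. For a character $\psi$ of $G$, the Fourier coefficient $\widehat F(\psi)=|\int_{B^*}\psi\,d\mu|^2/\mu(B^*)$ is non-negative. Hence the Fourier series converges absolutely, and
\begin{equation}\label{eq:wiener}
\sum_\psi\widehat F(\psi)=F(0)=1,
\end{equation}
by \eqref{eq:empty} applied to $2B$.

Let $W$ be the least power of $p$ with $W\ge Q^4$, so that $W\le Q^5\le T$. Regard $K_\fp$ as a subgroup of $K_S$, and let $H_0\subseteq H$ be its balls about $0$ of radii $t$ and $Wt$. The function $F$ is invariant under $H_0$, which has index $W$ in $H$. Let $F_H(z)$ be the mean of $F$ over $z+H$. Since $W|B|\ge\Delta$, Lemma~\ref{lem:cover} shows that every coset $z+H$ meets $\frac12B^*+\cO_S$. Therefore
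\begin{equation}\label{eq:mean}
F_H(z)\ge2^{-n}W^{-1}\ge Q^{-6}\qquad(z\in G).
\end{equation}
We also have $F-F_H=\sum'\widehat F(\psi)\psi$, where the dash restricts the sum to characters that are trivial on $H_0$ but not on $H$.

Suppose that the conclusion fails, so that $F(uz_r)=0$ for all $r$ and all values of $u$. Then \eqref{eq:mean} gives
\begin{equation}\label{eq:fourier}
Q^{-6}\le\sideset{}{'}\sum_\psi\widehat F(\psi)\,\E\Bigl|\frac1R\sum_{r=1}^R\psi(uz_r)\Bigr|.
\end{equation}
Fix $\psi$ in this sum. The largest ball of $K_\fp$ on which it is trivial has radius $t'$ with $t\le t'<Wt$. For $r\ne s$, the character $x\mapsto\psi(x(z_r-z_s))$ of $\Z_p$ is therefore $e(ax/q)$, where $p\nmid a$ and
\[
q=|z_r-z_s|_\fp/t'\in[T,T^3].
\]
Expanding the square and applying \eqref{eq:decay}, we obtain
\[
\E\Bigl|\frac1R\sum_{r=1}^R\psi(uz_r)\Bigr|^2\le\frac1R+T^{-\tau}\le2Q^{-13}.
\]
With \eqref{eq:wiener}, \eqref{eq:fourier} and the Cauchy--Schwarz inequality, this gives $Q^{-12}\le2Q^{-13}$. That is impossible, since $Q\ge4$.
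\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:large}]
Take $k,\tau,C_1$ from Proposition~\ref{P:random}, and put
\[
C_2=\max\{C_1,13/\tau,26/\beta\},\qquad L=\lceil(4k+2)/\beta\rceil,\qquad C_0=L(C_2+1).
\]
Let $T$ be the least power of $p$ with $T\ge Q^{C_2}$, and let $X=T^L\le Q^{C_0}$. Take $U\subseteq P$ from Lemma~\ref{lem:units}, and take the random unit $u$ and the box $P'$ from Proposition~\ref{P:random}. Suppose that the denominator of $\xi$ has norm greater than $Q^{C_0}$, and let $D$ be the box given by Lemma~\ref{lem:sep}.

\vspace{1ex}
\noindent{\bf Finding a cluster.}
For $0\le i\le L-2k$, let $D^{(i)}$ be obtained from $D$ by multiplying its $\fp$-radius by $T^i$. It has size $T^{i-L}Q^{-3}$, so it maps injectively to $G$ by \eqref{eq:empty}. Put
\[
M_i=\max_{z\in K_S}\#\{v\in U:v\xi\in z+D^{(i)}+\cO_S\}.
\]
Differences of elements of $U$ lie in $2P$, so Lemma~\ref{lem:sep} gives $M_0=1$. Averaging over $z\in G$ and using \eqref{eq:volume}, we also have
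\[
M_{L-2k}\ge\#U\cdot\mu(D^{(L-2k)})\ge T^{\beta L-2k}Q^{-4}\ge T^{\beta L-2k-1}\ge T^{\beta L/2}.
\]
Hence $M_{i+1}\ge T^{\beta/2}M_i$ for some $i<L-2k$.

Write $D^+=D^{(i+1)}$, let $\rho$ be its $\fp$-radius, and choose a translate $z+D^+$ attaining $M_{i+1}$. This translate is the disjoint union of $T$ translates of $D^{(i)}$, distinguished by their $\fp$-coordinates. Each accounts for at most $M_i$ elements of $U$, so at least $T^{\beta/2}\ge Q^{13}$ of them meet $U\xi+\cO_S$. We obtain $R\ge Q^{13}$ points $x_1,\dots,x_R\in U\xi+\cO_S$ with
\begin{equation}\label{eq:cluster}
x_r-x_s\in2D^+,\qquad\rho/T<|x_r-x_s|_\fp\le\rho\qquad(r\ne s).
\end{equation}

\vspace{1ex}
\noindent{\bf Dilating the cluster.}
The box $2D^+P'$ has $\fp$-radius $\rho$ and size at most $2^nQ^{-3}$. Reduce its $\fp$-radius to $t=\rho/T^3$, which makes the size less than $Q^{-3}$. Then enlarge its archimedean radii to obtain a box $B$ of size exactly $Q^{-3}$.

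Let $z_r$ agree with $x_r$ at $\fp$ and with $x_1$ in every other coordinate. By \eqref{eq:cluster}, Proposition~\ref{P:dilate} applies, so $uz_r\in2B^*+\cO_S$ for some $r$ and some value of $u$. The point $u(x_r-z_r)$ lies in $2D^+P'$ and has $\fp$-coordinate zero, so it lies in $B$. Hence $ux_r\in3B^*+\cO_S$. By \eqref{eq:invariance},
\[
m_S(\xi)=m_S(ux_r)\le3^nQ^{-3}<1/Q.\qedhere
\]
\end{proof}

\section{The case when the denominator is small}\label{sec:small}

In this section we show that a few primes deal with all small denominators at once. Let $\cP_y$ be the set of primes of $K$ that have degree one, are unramified over $\Q$, and have norm at most $y$. Minkowski's bound gives $n\le2\log\Delta$, and hence $2^n\le\Delta^2$.

\begin{prop}\label{P:small}
There is an absolute constant $c_0\in(0,1]$ with the following property. Suppose that $Z:=\exp(c_0\sqrt y)\ge\Delta^2$. Then $\#\cP_y\ge y/(3\log y)$, and there is a set $S_0\subseteq\cP_y$ with $\#S_0\le14\sqrt y$ such that
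\[
m_S(\xi)=1/N\fb
\]
whenever $S\supseteq S_0$ is finite and $\xi\in K\setminus\cO_S$ has denominator $\fb$ with $N\fb\le Z$.
\end{prop}

Let $\Cl_\fb$ be the ray class group modulo $\fb$, with no conditions at infinity. We extend its characters by zero to the primes dividing $\fb$. The following standard estimate is of the kind used by Bach \cite{Bach}.

\begin{lemma}\label{lem:primes}
Let $y\ge2$ and put $w(\fq)=(1-N\fq/y)\log N\fq$. For every character $\chi$ of $\Cl_\fb$,
\[
\sum_{\fq\in\cP_y}w(\fq)\chi(\fq)=\delta_\chi\,\frac y2+O\bigl(\sqrt y\log(\Delta N\fb)\bigr).
\]
Here $\delta_\chi$ is $1$ if $\chi$ is trivial and $0$ otherwise, and the implied constant is absolute.
\end{lemma}

\begin{proof}
Let $\chi^*$ be the primitive character inducing $\chi$, and put $A=\Delta N\fb$. By ERH for the ray class field, the non-trivial zeros of $L(s,\chi^*)$ have real part $\frac12$. By \cite[Lemmas~5.4 and~5.6]{LO}, the number of zeros with ordinate within $1$ of $t$ is $O(\log A+n\log(|t|+2))$, and $(L'/L)(\frac14+it,\chi^*)$ satisfies the same bound. Moving the line of integration to $\Re s=\frac14$ gives
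\[
-\frac1{2\pi i}\int_{2-i\infty}^{2+i\infty}\frac{L'}{L}(s,\chi^*)\frac{y^s\,ds}{s(s+1)}=\delta_\chi\,\frac y2+O(\sqrt y\log A).
\]
The left-hand side is the sum of $\chi^*(\fq^j)(1-N\fq^j/y)\log N\fq$ over prime powers of norm at most $y$. Terms whose norm is not prime lie above rational primes up to $\sqrt y$, and contribute $O(n\pi(\sqrt y)\log y)=O(\sqrt y\log\Delta)$. Primes dividing $\fb$ or the different contribute at most $\log A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:small}]
Choose $c_0$ so that the error in Lemma~\ref{lem:primes} is at most $y/10$ whenever $N\fb\le Z$. The total weight of $\cP_y$ is then at least $2y/5$, which gives the bound for $\#\cP_y$.

Choose $\fq\in\cP_y$ with probability proportional to $w(\fq)$. If $\chi$ is a non-trivial character of $\Cl_\fb$ with $N\fb\le Z$, then $|\E\,\chi(\fq)|\le\frac14$. So $\chi(\fq)=1$ with probability at most $\frac12(1+\frac14)=\frac58$. By Minkowski's bound and \eqref{eq:ideals}, the class number is at most $2^n\Delta$, and the number of pairs $(\fb,\chi)$ is at most
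\[
2^nZ^2\cdot2^n\Delta Z\le Z^6\le e^{6\sqrt y}.
\]
Since $13\log\frac85>6$, there is a positive probability that none of these characters equals $1$ at all of $\lceil13\sqrt y\,\rceil$ independently chosen primes. Let $S_0$ be such a choice. It generates $\Cl_\fb$ for every $\fb$ prime to $S_0$ with $N\fb\le Z$.

Now let $S$, $\xi$ and $\fb$ be as in the statement. Since $S$ generates the class group, $\fb\cO_S=b\cO_S$ for some $b$. The element $a=b\xi\in\cO_S$ is prime to $\fb$. Since $S$ generates $\Cl_\fb$, we may write $a=\lambda u$, with $u\in\cO_S^\times$ and with $\lambda$ multiplicatively congruent to $1$ modulo $\fb$. Then $\gamma=(a-u)/b$ lies in $\cO_S$, and
\[
N_S(\xi-\gamma)=N_S(u/b)=1/N\fb.
\]
The result follows from \eqref{eq:trivial}.
\end{proof}

\section{Proof of Theorems \ref{T:size} and \ref{T:number}}\label{sec:proof}

Both theorems follow from the next statement, which also determines all the large values of $m_S$.

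\begin{theorem}\label{T:both}
Let $0<\eps\le\frac14$. There is a constant $C_3=C_3(\eps)$ such that, for every $K\ne\Q$ and every $y\ge C_3\log^2\Delta$, some set $S_y$ of at most $2y^{1/2+\eps}$ primes of norm at most $y$ has the following property. If $S\supseteq S_y$ is finite and $\xi\in K\setminus\cO_S$ has denominator $\fb$, then
\[
m_S(\xi)=1/N\fb\qquad\text{or}\qquad m_S(\xi)<\exp(-\sqrt y/C_3).
\]
\end{theorem}

\begin{proof}
Let $C_0=C_0(\eps/2)$ be the constant of Theorem~\ref{T:large}, and put
\[
Z=\exp(c_0\sqrt y),\qquad Q=Z^{1/C_0},\qquad J=\lceil y^{1/2+\eps}\rceil.
\]
We have $y\ge C_3$, since $\Delta\ge3$. If $C_3$ is large enough in terms of $\eps$, then
\[
Q\ge\max\{\Delta^2,\ y^2,\ \exp(\sqrt y/C_3)\},
\]
and also $J+1\le y/(3\log y)$ and $14\sqrt y+J+1\le2y^{1/2+\eps}$. Let $S_y$ be the union of the set $S_0$ of Proposition~\ref{P:small} with any $J+1$ primes of $\cP_y$, and call one of the latter $\fp$. If $N\fb\le Z$, then Proposition~\ref{P:small} gives the first alternative.

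Let $Q\le X\le Z$ and put $j=\lfloor\log X/\log y\rfloor$, so that $2\le j\le\sqrt y$. Counting products of $j$ of the other $J$ primes, we find
\[
\Psi(X)\ge\binom Jj\ge(J/j)^j\ge y^{\eps j}\ge(X/y)^\eps\ge X^{\eps/2}.
\]
Thus \eqref{eq:smooth} holds with $\alpha=\eps/2$, and $Q\ge\max\{2^n,\Delta,p\}$. If $N\fb>Z=Q^{C_0}$, then Theorem~\ref{T:large} gives $m_S(\xi)<1/Q$, and hence the second alternative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:size}]
Let $C_3=C_3(\frac14)$. Choose $C\ge C_3$ so that $\exp(\sqrt y/C_3)\ge y+1$ for all $y\ge C$, and put $y=\max\{C\log^2\Delta,\Lambda-1\}$. Then $S$ contains every prime of norm at most $y$, so it contains $S_y$. A non-trivial denominator has norm at least $\Lambda$, so both alternatives in Theorem~\ref{T:both} give $m_S(\xi)\le1/\Lambda<1$. By \eqref{eq:trivial}, equality holds when the denominator is a prime of norm $\Lambda$.
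\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:number}]
We may assume that $\eps\le\frac12$. Apply Theorem~\ref{T:both} with $\eps/2$ in place of $\eps$ and with $y=C_3\log^2\Delta$. Both alternatives give $m_S(\xi)<1$, and $\#S_y\ll_\eps(\log\Delta)^{1+\eps}$.
\end{proof}

\begin{rem}
\textnormal{A zero-free half-plane $\Re s>\theta$ for finite-order Hecke $L$-functions, with an absolute $\theta<1$, can replace ERH; see \cite{Liu2} for such half-planes. The error in Lemma~\ref{lem:primes} becomes $O(y^\theta\log(\Delta N\fb))$, and $y^{1-\theta}$ replaces $\sqrt y$ afterwards. The bound for the norms becomes $(\log\Delta)^{1/(1-\theta)}$, and the bound for the number of primes is unchanged.}
\end{rem}

\section{Lower bounds for cyclic cubic fields}\label{sec:lower}

We finish with the examples, which use only that $S$ generates the class group when $\cO_S$ is norm-Euclidean.

\begin{proof}[Proof of Proposition~\ref{P:lower}]
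For (i), choose a cubic character modulo each of the first $t$ primes congruent to $1$ modulo $3$. Let $K$ be the cyclic cubic field attached to their product. By genus theory its class group has $3$-rank at least $t-1$, so $\#S\ge t-1$. Since $\log\Delta\asymp t\log t$, the claim follows.

For (ii), let $y$ be large. Choose a cubic character modulo each of the first $3^{\pi(y)+1}+1$ primes that exceed $y$ and are congruent to $1$ modulo~$3$. Four of these characters, say $\chi_1,\dots,\chi_4$, agree at every prime up to $y$. Put $\chi=\chi_1\overline{\chi_2}$ and $\chi'=\chi_3\overline{\chi_4}$. Let $K$ be the cubic field attached to $\chi\chi'$, and let $K'$ be the field of degree $9$ attached to the group generated by $\chi$ and $\chi'$.

Each of the four moduli has ramification index $3$ in both $K$ and $K'$, so $K'/K$ is unramified. Every rational prime up to $y$ splits completely in $K'$. The primes of $K$ of norm at most $y$ therefore lie in a subgroup of index $3$ in the class group, and $S$ must contain a prime of larger norm. Finally, $\Delta>y$ and $\log\Delta\ll\pi(y)\ll y/\log y$. Thus we obtain infinitely many fields, and $y\gg\log\Delta\log\log\Delta$.
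\end{proof}

\end{document}
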